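\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Leray's problem in generic three-dimensional domains]{Existence theorems for the steady-state Navier-Stokes equations with arbitrary fluxes in generic three-dimensional bounded domains}
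\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Leray's problem for the steady-state Navier-Stokes equations with the nonhomogeneous no-slip condition in three dimensions. We prove that a Baire-generic H\"older perturbation of the boundary of any smooth bounded domain yields a domain in which the problem is solvable for every viscosity, every force and every boundary datum of zero total flux. No symmetry is assumed, and the fluxes through the boundary components may have any size and sign. For data of bounded size, solvability holds for an open dense set of perturbations, and hence for a dense set of smooth domains. For a prescribed smooth domain the problem remains open. There we show that Leray's a priori estimate can fail only if a fixed fraction of the Dirichlet integral concentrates in a boundary layer of Kato's width. The proofs rest on a weighted energy inequality whose weight solves the adjoint of the equation for the total head pressure.
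\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subseteq\BR^3$ be a bounded domain whose $C^\infty$-boundary $\Sigma$ has the connected components $\Gamma_0,\dots,\Gamma_N$. A steady viscous incompressible flow in $\Omega$ with prescribed velocity at the walls is governed by
\begin{equation}\label{NS}
\left\{\begin{aligned}
-\nu\Delta u+(u\cdot\nabla)u+\nabla p&=f&&\text{in }\Omega,\\
\dv u&=0&&\text{in }\Omega,\\
u&=a&&\text{on }\partial\Omega .
\end{aligned}\right.
\end{equation}
The unknowns are the velocity $u$ and the pressure $p$. The viscosity $\nu>0$, the force $f$ and the boundary datum $a$ are given. If $n$ denotes the unit outer normal, a solution can exist only when
\begin{equation}\label{flux}
\sum_{j=0}^N\int_{\Gamma_j}a\cdot n\,dS=0 .
\end{equation}
Leray \cite{Le} solved \eqref{NS} in 1933 under the assumption that each term of this sum vanishes. Leray's problem asks whether \eqref{flux} alone suffices.

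Existence is known for small fluxes (see \cite{Ga,KY} and the references there), for certain data close to potential flows \cite{FM}, and for planar flows with a mirror symmetry \cite{Am}. The extension method of Leray and Hopf \cite{Ho} cannot treat general fluxes \cite{Ta,FKY}. Korobkov, Pileckas and Russo \cite{KPR} solved the problem in planar domains, and in axially symmetric domains with axially symmetric data; see also the book \cite{KPRbook}. Their theorem was extended to helically invariant flows by Korobkov, Lyu and Weng \cite{KLW}, and recently to planar and axially symmetric Lipschitz domains by Zhang \cite{Zh}. Galdi and Yamamoto \cite{GY} adapted the method to planar flows with slip boundary conditions. They point out that their argument does not carry over to three dimensions, and that the three-dimensional no-slip problem is open. To our knowledge, every existence theorem for \eqref{NS} that allows arbitrary fluxes and large forces in three dimensions requires a continuous symmetry.

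Our aim is to remove the symmetry. We consider the domains obtained by displacing $\Sigma$ along its normals by a H\"older continuous function, and we prove that in a residual set of these domains the problem is solvable for \emph{all} data (Theorem \ref{theo1}). For data of size at most $M$, the problem is solvable in an open dense set of domains, and so in a dense set of smooth ones (Theorem \ref{theo2}).

The proof does not pass to an Euler limit and does not use Bernoulli's law. For $\nu=1$ and $f=0$, the total head pressure $\Phi=p+\frac12\abs u^2$ satisfies
\[
\Delta\Phi-u\cdot\nabla\Phi=\abs{\curl u}^2 .
\]
We multiply this equation by a positive solution $\psi$ of the adjoint equation. In weak form, this means testing \eqref{NS} with the solenoidal field $\psi u+\nabla\psi$. The ratio $\sup\psi/\inf\psi$ is bounded in terms of the data, however large $u$ is. The Dirichlet integral is therefore controlled by a single error term, which arises because $\nabla\psi$ does not vanish on the boundary.

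On a smooth wall our bound for this error has the same order as the Dirichlet integral. To make the error smaller, we attach to the wall a family of short, thin needles. They are dense enough to slow the flow near the wall, so that $\psi$ can be flattened there. They are also thin enough for $\nabla\psi$ to be removed from them at little cost. One family of needles excludes solutions of one prescribed large norm. This is all that degree theory requires, and it is stable under small changes of the domain.

Several ingredients have precedents. Duality for the head pressure equation, with estimates independent of the solenoidal drift, goes back to Frehse and R\r{u}\v{z}i\v{c}ka \cite{FR}; see \cite{WY} for a recent development. Positive solutions of noncoercive Neumann problems were studied by Droniou and V\'azquez \cite{DV}, and our bounds for them use Stampacchia's truncations \cite{St}. The logarithmic correctors around the needles come from homogenization theory \cite{CM,Al}; see \cite{HH} for slender bodies.

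We stress that Leray's problem in a \emph{prescribed} smooth domain is not settled here. Our perturbations are small in a H\"older norm and in area, but not in $C^1$. For a prescribed smooth domain we prove only that large solutions, if they exist, must concentrate in a boundary layer of the width that appears in Kato's criterion \cite{Ka} for the inviscid limit (Theorem \ref{theo3}).

The paper is organized as follows. The theorems are stated in Section \ref{Results}. Section \ref{Prelim} contains the degree argument, the construction of the weight and the weighted energy inequality. The existence theorems are proved in Section \ref{Proof1}, and Theorem \ref{theo3} in Section \ref{Proof3}.

\section{Results}\label{Results}

We write $\norm{\cdot}_q$ for the norm of $L^q$. For a bounded domain $D\subseteq\BR^3$, let $V(D)$ be the closure in $W^{1,2}$ of the smooth solenoidal fields with compact support in $D$. Its elements are extended by zero. If $D$ is Lipschitz, $V(D)$ consists of all solenoidal fields in $W^{1,2}(\BR^3)$ that vanish almost everywhere outside $D$; see \cite[Section III.4]{Ga}. The space $W^{-1,2}(D)$ is the dual of $W^{1,2}_0(D)$, the latter being normed by $\norm{\nabla\cdot}_2$.

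\subsection{Weak solutions and perturbed domains}

\begin{defi}
By \emph{data} in $D$ we mean a number $\nu>0$, a field $A\in W^{1,2}(\BR^3)$ with $\dv A=0$ in $D$, and a force $f\in W^{-1,2}(D)$. Their \emph{size} is
\[
\nu^{-1}\norm A_{W^{1,2}(\BR^3)}+\nu^{-2}\norm f_{W^{-1,2}(D)} .
\]
A \emph{weak solution} to \eqref{NS} in $D$ is a field $u=A+w$, with $w\in V(D)$, such that
\begin{equation}\label{weak}
\nu\int_D\nabla u:\nabla\xi\,dx+\int_D(u\cdot\nabla)u\cdot\xi\,dx=\langle f,\xi\rangle\quad\text{for all }\xi\in V(D).
\end{equation}
\end{defi}

The boundary datum is $a=A|_{\partial D}$. When $D$ is Lipschitz, the data so obtained are exactly the fields $a\in W^{1/2,2}(\partial D)$ of zero total flux.

Fix $t_0>0$ such that $(y,t)\mapsto y-tn(y)$ maps $\Sigma\times(-2t_0,2t_0)$ diffeomorphically onto a neighborhood $U$ of $\Sigma$. For $\theta\in C(\Sigma)$ with $\norm\theta_\infty<t_0$, put
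\[
\Omega_\theta=(\Omega\setminus U)\cup\{y-tn(y):\ y\in\Sigma,\ \theta(y)<t<2t_0\}.
\]
This domain is homeomorphic to $\Omega$ and has $N+1$ boundary components. It is smooth, or Lipschitz, whenever $\theta$ is. Fix
\[
0\le\alpha\le10^{-3},
\]
let $X$ be the closure of $C^\infty(\Sigma)$ in $C^{0,\alpha}(\Sigma)\cap W^{1,1}(\Sigma)$, with $C^{0,0}=C$, and set
\[
\CO=\{\theta\in X:\norm\theta_\infty<t_0\}.
\]
The space $X$ contains all Lipschitz functions. Being open in a Banach space, $\CO$ is a Baire space.

\subsection{Existence results for arbitrarily large fluxes}

Our main result is the following.

\begin{theo}\label{theo1}
Let $\Omega\subseteq\BR^3$ be any smooth bounded domain. There is a dense $G_\delta$ subset $\CG$ of $\CO$ such that, for every $\theta\in\CG$, the problem \eqref{NS} in $\Omega_\theta$ has a weak solution for all data $\nu$, $A$, $f$.
\end{theo}

It is a consequence of the next theorem, which also covers smooth domains.

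\begin{theo}\label{theo2}
For every $M>0$ there is a dense subset $\CG_M$ of $\CO$, open with respect to the uniform norm, such that for every $\theta\in\CG_M$ the problem \eqref{NS} in $\Omega_\theta$ has a weak solution for all data of size at most $M$. In particular, the functions $\theta\in C^\infty(\Sigma)$ with this property are dense in $\CO$.
\end{theo}

Most of the boundary may be left unchanged.

\begin{cor}\label{cor}
For every $\epsilon>0$ there is $\theta\in\CG$ with $\theta\ge0$ and $\norm\theta_X<\epsilon$ which vanishes outside a subset of $\Sigma$ of area less than $\epsilon$.
\end{cor}

\begin{exam}
Let $\Omega=\{1<\abs x<2\}$ and $t_0=1/8$. Let $A$ coincide on $\{\frac12<\abs x<3\}$ with $\mathcal F x/(4\pi\abs x^3)+\curl H$, where $\mathcal F\in\BR$ and $H\in W^{2,2}(\BR^3)$ are arbitrary. For $\theta\in\CG$, the problem in $\Omega_\theta$ is solvable for all $\mathcal F$, $H$, $\nu$ and $f$. The sphere $\abs x=3/2$ still separates the two boundary components, so the obstruction to the Leray-Hopf method found in \cite{Ta,FKY} is still present when $\mathcal F\ne0$.
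\end{exam}

\begin{rema}
(i) No attempt has been made to optimize the exponent $10^{-3}$.

(ii) The smooth domains in Theorem \ref{theo2} depend on $M$. We do not assert that $\CG$ contains a Lipschitz function.

(iii) We do not bound all solutions in $\Omega_\theta$. We produce a sphere in $L^4$ on which no solution lies, and find a solution inside it.
\end{rema}

\subsection{A remark on a priori estimates in smooth domains}

Replacing $(u,A,f)$ by $(u/\nu,A/\nu,f/\nu^2)$ does not change the size of the data. From now on we therefore take $\nu=1$.

\begin{theo}\label{theo3}
Let $\Omega\subseteq\BR^3$ be a smooth bounded domain, and let $M,c_0>0$. There is $C=C(\Omega,M,c_0)$ with the following property. If $u=A+w$ is a weak solution in $\Omega$ with data of size at most $M$, and $J=\norm{\nabla w}_2\ge C$, then
\[
\int_{\{\dist(x,\partial\Omega)<c_0/J\}}\abs{\nabla w}^2\,dx\ \ge\ \frac1C\int_\Omega\abs{\nabla w}^2\,dx .
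\]
\end{theo}

The normalized field $u/J$ solves the Navier-Stokes equations with viscosity $1/J$, so the width of the layer is proportional to the viscosity, as in \cite{Ka}. By Lemma \ref{lem:degree} below, a smooth counterexample to Leray's problem would carry solutions with bounded data and $J\to\infty$. All of them would have to concentrate in this way.

\section{Preliminaries}\label{Prelim}

\subsection{The divergence equation}

\begin{lemm}[see {\cite[Section III.3]{Ga}}]\label{lem:Bog}
{\rm(i)} On a bounded Lipschitz domain $D$ there is a linear operator $\CB$ with $\dv\CB g=g$ which, for every $1<q<\infty$, maps the functions $g\in L^q(D)$ of mean zero boundedly into $W^{1,q}_0(D)$.

{\rm(ii)} Let $D\subseteq\BR^3$ be a bounded domain, star-shaped with respect to every point of a ball of radius $\tau$ contained in it. Then every $g\in L^2(D)$ of mean zero is the divergence of some $v\in W^{1,2}_0(D)$ with $\norm{\nabla v}_2\le c(\diam D/\tau)^4\norm g_2$, where $c$ is an absolute constant.
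\end{lemm}

We transport vector fields under a diffeomorphism $\Xi$ by the Piola transform
\[
\widehat v=(\det D\Xi)(D\Xi)^{-1}v\circ\Xi,\qquad\text{for which}\quad\dv\widehat v=(\det D\Xi)(\dv v)\circ\Xi .
\]

\subsection{Reduction to a sphere free of solutions}

Every force can be written as $\langle f,\xi\rangle=\int F:\nabla\xi\,dx$, where $F\in L^2(\BR^3)$ and $\norm F_2=\norm f_{W^{-1,2}(D)}$. Taking $\xi=w$ in \eqref{weak} gives
\[
\norm{\nabla w}_2^2=\int A\cdot(u\cdot\nabla)w\,dx+\int(F-\nabla A):\nabla w\,dx .
\]
Hence every weak solution with data of size at most $M$ satisfies
\begin{equation}\label{energy}
C^{-1}\norm w_4\le\norm{\nabla w}_2\le C(1+\norm w_4),
\end{equation}
where $C$ depends only on $M$ and on a bound for $\diam D$.

We call $R>0$ a \emph{gap} for $(D,M)$ if no weak solution in $D$ with data of size at most $M$ has $\norm w_4=R$.

\begin{lemm}\label{lem:degree}
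If $(D,M)$ has a gap, then \eqref{NS} has a weak solution in $D$ for all data of size at most $M$.
\end{lemm}

\begin{proof}
For $0\le\sigma\le1$ and $w\in L^4(D)$, put $u=w+\sigma A$ and define $T_\sigma w\in V(D)$ by
\[
\int\nabla T_\sigma w:\nabla\xi\,dx=\int u\cdot(u\cdot\nabla)\xi\,dx+\sigma\int(F-\nabla A):\nabla\xi\,dx,\qquad\xi\in V(D).
\]
Since $V(D)$ embeds compactly in $L^4(D)$, this is a compact homotopy in $L^4(D)$. Its fixed points give the weak solutions for the data $(\sigma A,\sigma f)$, so none of them lies on the sphere whose radius is the gap. If $w=\lambda T_0w$ with $0\le\lambda\le1$, testing with $w$ shows that $w=0$. Thus the Leray-Schauder degree of $I-T_1$ in the corresponding ball equals one.
\end{proof}

\begin{lemm}\label{lem:open}
Let $\theta\in\CO$ be Lipschitz, and let $R$ be a gap for $(\Omega_\theta,M)$. Then $R$ is a gap for $(\Omega_{\theta'},M)$ whenever $\theta'\in\CO$ and $\norm{\theta'-\theta}_\infty$ is small enough.
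\end{lemm}

\begin{proof}
Otherwise there are $\theta_k\to\theta$ uniformly and solutions $A_k+w_k$ in $\Omega_{\theta_k}$, with data $(A_k,F_k)$ of size at most $M$, such that $\norm{w_k}_4=R$. By \eqref{energy} we may assume that $w_k\rightharpoonup w$ and $A_k\rightharpoonup A$ in $W^{1,2}(\BR^3)$, that $F_k\rightharpoonup F$ in $L^2$, and that $w_k\to w$ in $L^4$.

The field $w$ is solenoidal and vanishes outside the closure of the Lipschitz domain $\Omega_\theta$, so $w\in V(\Omega_\theta)$. Every compact subset of $\Omega_\theta$ lies in $\Omega_{\theta_k}$ for large $k$. Therefore $\dv A=0$ in $\Omega_\theta$, and \eqref{weak} passes to the limit for compactly supported test fields. We obtain a solution in $\Omega_\theta$ with data of size at most $M$ and $\norm w_4=R$, a contradiction.
\end{proof}

\subsection{The weight}

For the rest of this section, $G$ is a smooth bounded domain, $R\ge2$, and
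\begin{equation}\label{standing}
w\in V(G),\qquad\norm{\nabla w}_2\le C_0R,\qquad\norm A_{W^{1,2}(\BR^3)}+\norm F_2\le M .
\end{equation}
No equation is assumed for $w$. Constants denoted by $C$ depend only on $G$, $M$ and $C_0$.

Let $U_0,\dots,U_N$ be disjoint nonempty open subsets of $G$. For a function $\psi$ with mean value $\overline\psi_j$ on $U_j$, put
\[
P\psi=\sum_j(\psi-\overline\psi_j)\,1_{U_j}.
\]

\begin{lemm}\label{lem:weight}
Let $0\le\kappa\le R$. There are constants $\Lambda\ge1$ and $\epsilon>0$, depending only on $G$ and $M$, and a smooth field $b$, vanishing within distance $\epsilon$ of $\partial G$, such that $\norm b_{C^1}\le C$ and
\begin{equation}\label{bsmall}
\Lambda\norm{A-b}_{L^3(G)}\norm w_6\le\tfrac12\norm{\nabla w}_2 .
\end{equation}
Moreover, there is a solution $\psi\in W^{2,4}(G)$ of
\begin{equation}\label{adjoint}
\Delta\psi+\dv\big(\psi(w+b)\big)=\kappa P\psi\ \text{ in }G,\qquad\partial_n\psi=0\ \text{ on }\partial G,
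\end{equation}
which satisfies
\begin{gather}
1\le\psi\le\Lambda,\qquad\norm{\nabla\psi}_2+\kappa^{1/2}\norm{P\psi}_2\le C,\label{psi1}\\
\norm{\nabla\psi}_4\le CR^{1/2},\qquad\norm\psi_{W^{2,2}}\le CR,\qquad\norm\psi_{W^{2,4}}\le CR^3 .\label{psi2}
\end{gather}
\end{lemm}

\begin{proof}
Mollify $A$ at scale $\epsilon$, and multiply the result by a cut-off function which vanishes within distance $\epsilon$ of $\partial G$ and equals one beyond distance $2\epsilon$. This gives a field $b$ with
\[
\norm b_6\le cM,\qquad\norm{A-b}_{L^3(G)}\le cM\epsilon^{1/6},\qquad c=c(G).
\]
It need not be solenoidal. The constant $\Lambda$ found below depends on $b$ only through the first bound. We then fix $\epsilon$ so that \eqref{bsmall} holds.

\textbf{Step 1: Existence.} The weak form of \eqref{adjoint} is
\begin{equation}\label{adjweak}
\int_G\big(\nabla\psi+\psi(w+b)\big)\cdot\nabla\phi\,dx+\kappa\int_G\phi\,P\psi\,dx=0\quad\text{for all }\phi\in W^{1,2}(G).
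\end{equation}
Since $w+b\in L^6$, the left-hand side defines a compact perturbation of the Riesz isomorphism from $W^{1,2}(G)$ onto its dual. This operator is not onto, because the left-hand side always vanishes for $\phi=1$. Hence \eqref{adjweak} has a solution $\psi\ne0$. We may assume that $\psi>0$ on a set of positive measure.

\textbf{Step 2: Two-sided bound.} Let $I\subseteq(0,\infty)$ be an interval bounded away from zero. Take $\phi=H(\psi)$ in \eqref{adjweak}, where $H$ is Lipschitz with $H'(t)=t^{-2}1_I(t)$. The term containing $w$ vanishes, since $\psi\nabla H(\psi)$ is the gradient of a $W^{1,2}$ function. The term containing $\kappa$ is nonnegative, since $H$ is nondecreasing and
\[
\int_{U_j}(\psi-\overline\psi_j)H(\psi)\,dx=\int_{U_j}(\psi-\overline\psi_j)\big(H(\psi)-H(\overline\psi_j)\big)\,dx .
\]
By the Schwarz and H\"older inequalities,
\[
\int_{\{\psi\in I\}}\frac{\abs{\nabla\psi}^2}{\psi^2}\,dx\le\int_{\{\psi\in I\}}\abs b^2\,dx\le\norm b_6^2\,\abs{\{\psi\in I\}}^{2/3}.
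\]
For $t>0$ let $v=\log\max\{\psi,t\}$. It follows that, for every real $k$,
\[
\norm{\nabla(v-k)_\pm}_2\le\norm b_6\,\abs{\{(v-k)_\pm>0\}}^{1/3}.
\]
Let $k_0$ be a median of $v$, and let $\mu(k)=\abs{\{v>k\}}$. For $k\ge k_0$ the function $(v-k)_+$ vanishes on at least half of $G$. The Sobolev-Poincar\'e inequality then gives
\[
\mu(h)\le\Big(\frac{c\norm b_6}{h-k}\Big)^6\mu(k)^2,\qquad h>k\ge k_0 .
\]
By Stampacchia's iteration lemma \cite[Lemme 4.1]{St}, $v\le k_0+c\norm b_6$. In the same way, $v\ge k_0-c\norm b_6$. Here $c$ depends only on $G$. Thus $\psi$ is bounded above, and letting $t\to0$ shows that
\[
\operatorname{ess\,inf}\psi\ge e^{-2c\norm b_6}\operatorname{ess\,sup}\psi>0 .
\]
After multiplying $\psi$ by a constant, we have $1\le\psi\le\Lambda$ with $\Lambda=\Lambda(G,M)$. The choice $\phi=\psi$ gives the rest of \eqref{psi1}.

\textbf{Step 3: Derivatives.} We have
\[
\Delta\psi=-w\cdot\nabla\psi-\dv(\psi b)+\kappa P\psi .
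\]
As $w\in L^6$, regularity theory for the Neumann problem gives $\psi\in W^{2,q}$ successively for $q=\frac32,2,3,4$. Since $w\in V(G)$, integration by parts yields
\[
-\int_G(w\cdot\nabla\psi)\Delta\psi\,dx=\sum_{k,l}\int_G\partial_kw_l\,\partial_k\psi\,\partial_l\psi\,dx .
\]
Consequently
\[
\norm{\Delta\psi}_2^2\le CR\norm{\nabla\psi}_4^2+C(1+\kappa^{1/2})\norm{\Delta\psi}_2 .
\]
Combine this with $\norm\psi_{W^{2,2}}\le C(\norm{\Delta\psi}_2+1)$ and the Gagliardo-Nirenberg inequality
\begin{equation}\label{GN}
\norm{\nabla\psi}_4^2\le C\norm\psi_\infty\norm\psi_{W^{2,2}}
\end{equation}
to get the first two bounds in \eqref{psi2}. Finally, $\norm{w\cdot\nabla\psi}_3\le\norm w_6\norm{\nabla\psi}_6\le CR^2$ gives $\norm\psi_{W^{2,3}}\le CR^2$. Then $\norm{w\cdot\nabla\psi}_4\le\norm w_6\norm{\nabla\psi}_{12}\le CR^3$ gives the last bound.
\end{proof}

\subsection{A weighted energy inequality}

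Put $u=A+w$ and $\omega=\curl w$. For $\xi\in V(G)$ define
\[
\CN(\xi)=\int_G(\nabla u-F):\nabla\xi\,dx+\int_G(u\cdot\nabla)u\cdot\xi\,dx .
\]

\begin{lemm}\label{lem:key}
Let $b$ and $\Lambda$ be as in Lemma \ref{lem:weight}. Let $\varphi\in W^{2,4}(G)$ with $1\le\varphi\le\Lambda$, let $Y\in W^{1,2}(G)$, and put
\[
\zeta=\nabla\varphi+\varphi b+Y,\qquad\xi=\varphi w+\zeta .
\]
Assume that $\xi\in V(G)$, that $\norm{\nabla\varphi}_4+\norm Y_4\le C_1R^{1/2}$, and that $\norm\zeta_{W^{1,2}}\le C_1R$. Then, with $C$ depending also on $C_1$,
\begin{equation}\label{key}
\frac12\norm{\nabla w}_2^2\le\CN(\xi)+\Big|\int_G\omega\cdot(\curl Y+w\times Y)\,dx\Big|+CR^{3/2}.
\end{equation}
\end{lemm}

\begin{proof}
The assumptions give
\[
\norm\zeta_4\le CR^{1/2},\qquad\norm\xi_4\le CR,\qquad\norm{\nabla\xi}_2\le CR^{3/2}.
\]
Since $\xi\in V(G)$, we may replace $\nabla w:\nabla\xi$ by $\omega\cdot\curl\xi$, and $(u\cdot\nabla)u$ by $\curl u\times u$, under the integral sign. Now
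\begin{align*}
\omega\cdot\curl\xi&=\varphi\abs\omega^2-(\omega\times w)\cdot\nabla\varphi+\omega\cdot\curl(\varphi b+Y),\\
(\curl u\times u)\cdot\xi&=(\omega\times w)\cdot(\zeta-\varphi A)+(\omega\times A+\curl A\times w)\cdot\zeta+(\curl A\times A)\cdot\xi .
\end{align*}
The terms $(\omega\times w)\cdot\nabla\varphi$ cancel in the sum. By H\"older's inequality, the integrals of $(\nabla A-F):\nabla\xi$, of $\omega\cdot\curl(\varphi b)$, and of the last two terms in the second line are $O(R^{3/2})$. Hence
\[
\CN(\xi)=\int_G\varphi\abs\omega^2\,dx+\int_G\varphi\,(\omega\times w)\cdot(b-A)\,dx+\int_G\omega\cdot(\curl Y+w\times Y)\,dx+O(R^{3/2}).
\]
The first integral is at least $\norm\omega_2^2=\norm{\nabla w}_2^2$. By \eqref{bsmall}, the second is at most $\frac12\norm{\nabla w}_2^2$ in absolute value.
\end{proof}

\section{Proof of Theorems \ref{theo1} and \ref{theo2}}\label{Proof1}

\subsection{Construction of the domains}

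Fix a smooth $\theta_0\in\CO$ and a number $M>0$, and put $G=\Omega_{\theta_0}$. In this section, constants depend only on $\Omega$, $\theta_0$ and $M$, and $R$ is large in terms of them. We set
\begin{equation}\label{param}
L=\log R,\quad\delta=R^{-1/30},\quad\ell=4\delta,\quad s=R^{-3/4},\quad\kappa=R^{1/4},\quad\rho=R^{-16},\quad r=\rho^2 .
\end{equation}
Let $\{y_i\}$ be a maximal $s$-separated subset of $\Sigma$ for the geodesic distance. It has at most $Cs^{-2}$ points. Define the Lipschitz function
\[
\theta_R(y)=\theta_0(y)+\ell\sum_i\Big(1-\frac{\dist_\Sigma(y,y_i)}r\Big)_+ .
\]
The difference $\theta_R-\theta_0$ is supported in a set of area at most $Cs^{-2}r^2$. Since $32\alpha<1/30$,
\begin{equation}\label{close}
\norm{\theta_R-\theta_0}_X\le C(\ell r^{-\alpha}+s^{-2}\ell r)\to0\quad\text{as }R\to\infty .
\end{equation}
The main step is the following statement.

\begin{prop}\label{prop:gap}
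For all sufficiently large $R$, the number $R$ is a gap for $(\Omega_{\theta_R},M)$.
\end{prop}

Near $\partial G$ we use the coordinates $x=y-(\theta_0(y)+z)n(y)$, where $y\in\Sigma$ and $0<z<t_0$. The depth $z$ is comparable to $\dist(x,\partial G)$. Let $\Xi_i(y',z)$ be the chart obtained by writing $y$ in geodesic normal coordinates $y'\in\BR^2$ centered at $y_i$. These charts and their inverses have derivatives bounded independently of $i$ and $R$. Put
\[
K=\{z>0,\ \abs{y'}\le r(1-z/\ell)\},\qquad T=\{\abs{y'}<s/2,\ \delta/2<z<\ell+2s\}.
\]
The domain $D=\Omega_{\theta_R}$ is obtained from $G$ by removing the \emph{needles} $\Xi_i(K)$. The tubes $T_i=\Xi_i(T)$ are disjoint and lie in the layer
\[
S=\{x\in G:\ 0<z<\ell+2s\}.
\]
We denote by $x_i(z)=\Xi_i(0,z)$ the axis of the $i$-th needle.

Suppose that $u=A+w$ is a weak solution in $D$, with data of size at most $M$ and $\norm w_4=R$. By \eqref{energy},
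\begin{equation}\label{size}
C^{-1}R\le\norm{\nabla w}_2\le CR .
\end{equation}
Thus \eqref{standing} holds, $w$ vanishes on the needles, and
\begin{equation}\label{eqD}
\CN(\xi)=0\quad\text{for all }\xi\in V(D).
\end{equation}
We shall show that this is impossible for large $R$.

\subsection{Cutting off the weight near the wall}

We first show that the needles slow down the flow.

\begin{lemm}\label{lem:screen}
We have $\norm w_{L^2(S)}\le CsL^{1/2}R=CR^{1/4}L^{1/2}$.
\end{lemm}

\begin{proof}
A $W^{1,2}$ function on a planar disc of radius $s$ which vanishes on the concentric disc of radius $r'\le s/2$ satisfies $\int\abs v^2\le Cs^2\log(s/r')\int\abs{\nabla v}^2$. The geodesic discs of radius $s$ about the points $y_i$ cover $\Sigma$ with bounded overlap. On almost every surface of constant depth $z<\ell-s$ we apply the inequality with $r'=rs/\ell$, and then integrate in $z$. This gives the bound on $\{z<\ell-s\}$. For the remaining part of $S$ use
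\[
\int_{\ell-2s}^{\ell+2s}\abs w^2\,dz\le C\int_{\ell-2s}^{\ell-s}\abs w^2\,dz+Cs^2\int_{\ell-2s}^{\ell+2s}\abs{\partial_zw}^2\,dz.\qedhere
\]
\end{proof}

Let $U_0,\dots,U_N$ be the components of $\{0<z<3\delta\}$, and let $Q_j=U_j\cap\{z>\delta\}$. Take $b$ and $\psi$ from Lemma \ref{lem:weight}, with these sets $U_j$ and with $\kappa$ from \eqref{param}. For large $R$ we have $b=0$ in $S$.

Choose $\eta\in C^\infty(\overline G)$ with $0\le\eta\le1$ and $\abs{\nabla^k\eta}\le C\delta^{-k}$ for $k=1,2$, such that $\eta=0$ on $\{z\le\delta\}$ and $\eta=1$ outside $\{z<2\delta\}$. Put
\[
\varphi=\psi-(1-\eta)P\psi .
\]
Then $1\le\varphi\le\Lambda$, $\varphi b=\psi b$ and $\nabla\varphi=\eta\nabla\psi+(P\psi)\nabla\eta$. By \eqref{adjoint},
\[
g:=\dv(\varphi w+\eta\nabla\psi+\psi b)=\kappa\eta P\psi+\nabla\eta\cdot(wP\psi+\nabla\psi).
\]
This function vanishes outside $\bigcup_jQ_j$. It has mean zero on each $Q_j$: take $\phi=(1-\eta)1_{U_j}$ in \eqref{adjweak}, and use $\int_{U_j}P\psi\,dx=0$ and $\int_{U_j}w\cdot\nabla\eta\,dx=0$.

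Dilating the depth $z$ maps $Q_j$ onto a fixed smooth shell. Apply Lemma \ref{lem:Bog} (i) there, and return by the Piola transform. Only differentiation in $z$ costs a factor $\delta^{-1}$. We obtain a field $Z$, vanishing outside $\bigcup_jQ_j$, such that
\begin{equation}\label{Z}
\dv Z=g,\qquad\norm Z_{W^{1,q}(G)}\le C\delta^{-1}\norm g_q\quad\text{for }q=\tfrac65,\,2,\,4 .
\end{equation}
By \eqref{psi1} we have $\abs{P\psi}\le\Lambda$ and $\norm{P\psi}_3\le C\kappa^{-1/3}$. Lemma \ref{lem:screen} therefore gives
\begin{align*}
\norm g_{6/5}&\le C\kappa^{1/2}+C\delta^{-1}\big(\kappa^{-1/3}\norm w_{L^2(S)}+1\big)\le C\delta^{-1}R^{1/6}L^{1/2},\\
\norm g_2&\le C\delta^{-1}R^{1/4}L^{1/2},\qquad\norm g_4\le C\delta^{-1}R .
\end{align*}
Since $W^{1,6/5}\hookrightarrow L^2$, it follows from \eqref{Z} that
\begin{equation}\label{Zest}
\norm Z_2\le CR^{7/30}L^{1/2},\qquad\norm Z_{W^{1,2}}\le CR^{1/3},\qquad\norm Z_{W^{1,4}}\le CR^2 .
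\end{equation}

Now define
\[
\zeta=\eta\nabla\psi+\psi b-Z,\qquad\xi=\varphi w+\zeta .
\]
The field $\zeta$ vanishes on $\{z\le\delta\}$, and $\xi\in V(G)$. From \eqref{psi2}, \eqref{Zest} and Morrey's inequality,
\begin{equation}\label{zeta}
\norm\zeta_{W^{1,2}}\le CR,\qquad\norm\zeta_{W^{1,4}}+\norm{(\zeta,\nabla\psi,Z)}_{C^{0,1/4}}\le CR^3 .
\end{equation}
We have $\zeta=\nabla\varphi+\varphi b+Y$ with $Y=-(P\psi)\nabla\eta-Z$. This field is supported in $\overline S$ and satisfies $\norm Y_{W^{1,2}}\le CR^{1/3}$. Also $\norm{\nabla\varphi}_4\le CR^{1/2}$, so Lemma \ref{lem:key} applies. By interpolation between $L^2(S)$ and $L^6$, we have $\norm w_{L^3(S)}\le CR^{5/8}L^{1/4}$. Hence
\[
\Big|\int_G\omega\cdot(\curl Y+w\times Y)\,dx\Big|\le CR\big(1+\norm w_{L^3(S)}\big)\norm Y_{W^{1,2}}\le CR^{47/24}L^{1/4}.
\]
In view of \eqref{key} and \eqref{size}, for large $R$,
\begin{equation}\label{lower}
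\CN(\xi)\ge C^{-1}R^2 .
\end{equation}
This does not yet contradict \eqref{eqD}, because $\xi=\zeta$ on the needles.

\subsection{An estimate along the needles}

Let $I=(\delta,\ell+s)$. The bounds obtained so far would give $CR^2L$ for the sum in the next lemma, which just fails to be enough. We gain by using the equation for $\psi$ at small scales and the boundedness of $\psi$ at large scales.

\begin{lemm}\label{lem:line}
We have $\displaystyle\sum_i\int_I\abs{\zeta(x_i(z))}^2\,dz\le CR^2(\log L)^2$.
\end{lemm}

\begin{proof}
Put $v=(\nabla\psi,\,L^{-1/2}w,\,LZ)$. By \eqref{psi1}, \eqref{psi2}, \eqref{size}, \eqref{Zest} and Lemma \ref{lem:screen},
\[
\int_S\big(\abs{\nabla v}^2+s^{-2}\abs v^2\big)\,dx\le CR^2 .
\]
For $\delta/2<z<\ell+2s$ define $h_i(z)\ge0$ by
\[
h_i(z)^2=\int_{\abs{y'}<s/2}\big(\abs{\nabla v}^2+s^{-2}\abs v^2\big)(\Xi_i(y',z))\,dy',
\]
and let $h_i=0$ for other $z$. Let $m_i=\big(\mathcal M(h_i^{6/5})\big)^{5/6}$, where $\mathcal M$ is the Hardy-Littlewood maximal operator on $\BR$. Since $\mathcal M$ is bounded on $L^{5/3}$,
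\begin{equation}\label{maximal}
\sum_i\int_Im_i^2\,dz\le C\sum_i\int h_i^2\,dz\le CR^2 .
\end{equation}
Fix $i$ and $z\in I$ with $m=m_i(z)<\infty$, and write $x=x_i(z)$. In view of \eqref{maximal}, it suffices to prove that
\begin{equation}\label{pointwise}
\abs{\zeta(x)}\le C(m\log L+1).
\end{equation}

Let $\tau_k=2^{-k}c_1s$, and let $B_k$ be the ball of radius $\tau_k$ about $x$. For a small fixed $c_1$,
\[
B_k\subseteq\Xi_i\big(\{(y',z'):\abs{y'}<C\tau_k,\ \abs{z'-z}<C\tau_k\}\big)\subseteq T_i .
\]
Denote by $[\,\cdot\,]_k$ the mean value over $B_k$. Let $k_*$ be the first index with $\tau_{k_*}\le\rho$, so that $k_*\le CL$. The Sobolev-Poincar\'e inequality, followed by H\"older's inequality in $y'$, gives
\[
\big[\abs{v-[v]_k}^2\big]_k^{1/2}\le C\tau_k\big[\abs{\nabla v}^{6/5}\big]_k^{5/6}\le C\Big(\frac1{\tau_k}\int_{\abs{z'-z}<C\tau_k}h_i^{6/5}\,dz'\Big)^{5/6}\le Cm .
\]
Similarly, $\abs{[v]_0}\le C\mathcal Mh_i(z)\le Cm$. Consequently
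\begin{equation}\label{steps}
\abs{[v]_{k+1}-[v]_k}\le Cm,\qquad[\abs v^2]_k^{1/2}\le CLm\qquad(0\le k\le k_*).
\end{equation}
In particular,
\begin{equation}\label{means}
\abs{[Z]_{k_*}}\le Cm,\qquad\big[\abs w\abs{\nabla\psi}\big]_k\le CL^{5/2}m^2\qquad(0\le k\le k_*).
\end{equation}

It remains to estimate $a_k=[\nabla\psi]_k$. The divergence theorem gives $\abs{a_k}\le C\Lambda/\tau_k$. The radial function $\abs{B_{k+1}}^{-1}1_{B_{k+1}}-\abs{B_k}^{-1}1_{B_k}$ has integral zero. It is therefore the Laplacian of a radial function $H\in W^{2,\infty}(\BR^3)$, supported in $\overline{B_k}$, with $\abs{\nabla H}\le C\tau_k^{-2}$. Thus
\[
a_{k+1}-a_k=\int\nabla\psi\,\Delta H\,dx=\int\Delta\psi\,\nabla H\,dx .
\]
In $S$ we have $\abs{\Delta\psi}\le\abs w\abs{\nabla\psi}+\kappa\Lambda$. Together with \eqref{steps} and \eqref{means}, this yields
\[
\abs{a_{k+1}-a_k}\le Cm\min\{1,\,\tau_kmL^{5/2}\}+C\tau_k\kappa\qquad(0\le k<k_*).
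\]
Let $k_1$ be the smaller of $k_*$ and the first index $k$ with $\tau_km\le1$. Then $\abs{a_{k_1}}\le Cm$. For $k_1=0$ this was shown above, and for $k_1\ge1$ it follows from $1/\tau_{k_1}<2m$. For $k_1\le k<k_*$ we have $\tau_km\le2^{k_1-k}$. Hence
\[
\abs{a_{k_*}}\le Cm+Cm\sum_{j\ge0}\min\{1,2^{-j}L^{5/2}\}+Cs\kappa\le C(m\log L+1).
\]
Finally, by \eqref{zeta}, the values of $\nabla\psi$ and $Z$ at $x$ differ from their means over $B_{k_*}$ by at most $CR^3\rho^{1/4}\le C$. Since $\zeta=\eta\nabla\psi-Z$ in $S$, this proves \eqref{pointwise}.
\end{proof}

\subsection{Removing the test field from the needles}

\begin{lemm}\label{lem:tube}
Every $g_0\in L^2(T\setminus K)$ of mean zero is the divergence of some $v\in W^{1,2}_0(T\setminus K)$ with $\norm{\nabla v}_2\le Cs^{-4}\norm{g_0}_2$.
\end{lemm}

\begin{proof}
For $j=0,\dots,5$ let $E_j$ be the part of $T\setminus K$ in the open sector $\abs{\arg y'-j\pi/3}<\pi/3$. Let $B\subseteq E_j$ be the ball of radius $s/20$ centered at mid-height on the bisector of this sector, at distance $s/4$ from the axis.

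Take a point of $E_j$, and let $e$ be the unit vector in the direction of its $y'$-component. The half-space $\{y'\cdot e>r(1-z/\ell)\}$ contains this point and does not meet $K$. It also contains $B$, since $y'\cdot e\ge s/8-s/20>r$ there. As $T$ and the sector are convex, $E_j$ is star-shaped with respect to every point of $B$.

The sets $E_j$ cover $T\setminus K$ up to a null set, and consecutive ones overlap in a set of volume at least $\abs T/10$. Hence $g_0=\sum_jg_j$, where $g_j$ vanishes outside $E_j$, has mean zero, and satisfies $\norm{g_j}_2\le C\norm{g_0}_2$. Apply Lemma \ref{lem:Bog} (ii) to each $g_j$.
\end{proof}

\begin{lemm}\label{lem:lift}
There is $\xi_*\in V(G)$ which equals $\zeta$ on the needles and satisfies
\[
\norm{\nabla\xi_*}_2\le CRL^{-1/2}\log L,\qquad\norm{\xi_*}_3\le CR^{-1/2}.
\]
\end{lemm}

\begin{proof}
Fix a smooth function $\chi_0$ which vanishes on $(-\infty,\frac12]$ and equals one on $[1,\infty)$. Put $\chi(y')=\chi_0(\log\abs{y'}/\log r)$. Then $\chi=1$ for $\abs{y'}\le r$, $\chi=0$ for $\abs{y'}\ge\rho$, and
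\[
\abs{y'}\abs{\nabla\chi}+\abs{y'}^2\abs{\nabla^2\chi}\le C/L .
\]
The fields
\[
W_1=\big(\partial_2(y_2'\chi),-\partial_1(y_2'\chi),0\big),\quad W_2=\big(-\partial_2(y_1'\chi),\partial_1(y_1'\chi),0\big),\quad W_3=(0,0,\chi)
\]
are solenoidal and independent of $z$. They equal the standard basis vectors for $\abs{y'}\le r$, vanish for $\abs{y'}\ge\rho$, and satisfy
\begin{equation}\label{W}
\abs{W_k}\le C,\qquad\int_{\BR^2}\abs{\nabla W_k}^2\,dy'\le\frac C{L^2}\int_r^\rho\frac{dt}t\le\frac CL .
\end{equation}
Let $\gamma(z)$ be a cut-off function with $\gamma=1$ for $z\le\ell$, $\gamma=0$ for $z\ge\ell+s$, and $\abs{\gamma'}\le C/s$.

Fix $i$, and let $\widehat\zeta$ be the Piola transform of $\zeta$ under $\Xi_i$. It vanishes for $z\le\delta$. It is solenoidal in the interior of $K$, because $\zeta=\xi$ on the needles. Put
\[
v_i=\sum_{k=1}^3\gamma\,\widehat\zeta_k\,W_k\in W^{1,2}_0(T).
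\]
Then $v_i=\widehat\zeta$ on $K\cap T$. So $\dv v_i$ vanishes on $K\cap T$ and has mean zero on $T\setminus K$. By H\"older's inequality and \eqref{zeta},
\begin{equation}\label{thin}
\norm{\nabla(\gamma\widehat\zeta)}_{L^2(T\cap\{\abs{y'}<\rho\})}\le C\rho^{1/2}s^{-1}R^3=CR^{-17/4}.
\end{equation}
Since $\dv v_i=\sum_kW_k\cdot\nabla(\gamma\widehat\zeta_k)$, Lemma \ref{lem:tube} provides $v_i'\in W^{1,2}_0(T\setminus K)$ with
\begin{equation}\label{vprime}
\dv v_i'=\dv v_i,\qquad\norm{\nabla v_i'}_2\le CR^{-5/4}.
\end{equation}
For $\abs{y'}<\rho$, the bound \eqref{zeta} gives $\abs{\widehat\zeta(y',z)}\le C\abs{\zeta(x_i(z))}+C$. Hence, by \eqref{W} and \eqref{thin},
\begin{equation}\label{vi}
\norm{\nabla v_i}_2^2\le\frac CL\int_I\abs{\zeta(x_i(z))}^2\,dz+C .
\end{equation}

Define $\xi_*$ in $T_i$ as the inverse Piola transform of $v_i-v_i'$, and put $\xi_*=0$ outside the tubes. Then $\xi_*\in V(G)$, and $\xi_*=\zeta$ on the needles. There are at most $CR^{3/2}$ tubes. Summing \eqref{vprime} and \eqref{vi}, and using Lemma \ref{lem:line}, we get
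\[
\norm{\nabla\xi_*}_2^2\le CR^2L^{-1}(\log L)^2+CR^{3/2}.
\]
The part of $\xi_*$ coming from the fields $v_i$ is bounded by $CR^3$ and is supported in a set of volume at most $C\rho^2s^{-2}$. Its $L^3$-norm is thus at most $CR^{-7}$. By \eqref{vprime}, the part coming from the fields $v_i'$ has $W^{1,2}$-norm at most $CR^{-1/2}$. This gives the bound for $\norm{\xi_*}_3$.
\end{proof}

\subsection{Arriving at a contradiction}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
The field $\xi-\xi_*$ is solenoidal and vanishes almost everywhere outside the Lipschitz domain $D$. Hence it belongs to $V(D)$, and \eqref{eqD} gives $\CN(\xi)=\CN(\xi_*)$. By \eqref{size} and Lemma \ref{lem:lift},
\[
\abs{\CN(\xi_*)}\le\big(\norm{\nabla u}_2+M\big)\norm{\nabla\xi_*}_2+\norm u_6\norm{\nabla u}_2\norm{\xi_*}_3\le CR^2\,\frac{\log L}{L^{1/2}} .
\]
For large $R$ this contradicts \eqref{lower}.
\end{proof}

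\begin{proof}[Proof of Theorems \ref{theo1} and \ref{theo2}]
Let $\CG_M$ be the interior in $\CO$, for the uniform norm, of the set of those $\theta$ for which $(\Omega_\theta,M)$ has a gap. It is also open in $X$. By Lemma \ref{lem:degree}, for $\theta\in\CG_M$ the problem is solvable for all data of size at most $M$.

Let $\theta_0\in\CO$ be smooth. By Proposition \ref{prop:gap} and Lemma \ref{lem:open}, $\theta_R\in\CG_M$ for large $R$. By \eqref{close}, $\theta_R\to\theta_0$ in $X$. Since smooth functions are dense in $\CO$, the open set $\CG_M$ is dense, and so is the set of its smooth elements. This proves Theorem \ref{theo2}. Theorem \ref{theo1} follows from Baire's theorem, with $\CG=\bigcap_{M\in\mathbb N}\CG_M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Put $\theta^{(0)}=0$. Given a smooth $\theta^{(k-1)}\in\CO$, apply the construction with $\theta_0=\theta^{(k-1)}$ and $M=k$, and mollify $\theta_R-\theta_0$. We obtain a smooth $\theta^{(k)}\in\CG_k$. The increment $\theta^{(k)}-\theta^{(k-1)}$ is nonnegative, is supported in a set of area less than $2^{-k}\epsilon$, and has as small a norm in $X$ as we wish. Choose the increments so small that their norms sum to less than $\epsilon$ and that, for every $k$, the limit lies in a ball about $\theta^{(k)}$ contained in $\CG_k$. The limit has the required properties.
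\end{proof}

\section{Proof of Theorem \ref{theo3}}\label{Proof3}

Take $G=\Omega$ and $R=J$, and let $b$ and $\psi$ be given by Lemma \ref{lem:weight} with $\kappa=0$. Constants may now depend on $c_0$. Write $d=\dist(\cdot,\partial\Omega)$ and $S=\{d<c_0/R\}$. For large $R$ the function $d$ is smooth on $\overline S$.

Let $\Psi$ be the harmonic function in $\Omega$ with $\Psi=\psi$ on $\partial\Omega$. The maximum principle, Dirichlet's principle, elliptic regularity and \eqref{GN} give
\[
1\le\Psi\le\Lambda,\qquad\norm{\nabla\Psi}_2\le C,\qquad\norm\Psi_{W^{2,2}}\le CR,\qquad\norm{\nabla\Psi}_4\le CR^{1/2}.
\]
By the interior estimates for harmonic functions,
\[
\abs{\nabla\Psi}+d\abs{\nabla^2\Psi}\le C/d,\qquad\norm{d\,\nabla^2\Psi}_4\le CR^{1/2},\qquad\norm{d\,\nabla^3\Psi}_2\le CR .
\]
Let $\mu(t)=t\chi(Rt/c_0)$, where $\chi\in C_0^\infty(-1,1)$ equals one near zero. Define
\[
Y=\curl\big(\mu(d)\,\nabla d\times\nabla\Psi\big)=-\mu'(d)\nabla_\tau\Psi+\mu(d)\curl(\nabla d\times\nabla\Psi),
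\]
where $\nabla_\tau\Psi=\nabla\Psi-(\nabla d\cdot\nabla\Psi)\nabla d$. This field is solenoidal and vanishes outside $S$. Since $\abs{\mu(t)}\le Ct$, $\abs{\mu'}\le C$ and $\abs{\mu''}\le CR$,
\begin{equation}\label{Y}
\abs Y\le C/d,\qquad\norm Y_4\le CR^{1/2},\qquad\norm Y_{W^{1,2}}\le CR .
\end{equation}

The term $\mu(d)\curl(\nabla d\times\nabla\Psi)$ has zero trace, because it lies in $W^{1,2}$ and its quotient by $d$ lies in $L^2$. As $\Psi=\psi$ and $\partial_n\psi=0$ on $\partial\Omega$, it follows that $Y=-\nabla\psi$ on $\partial\Omega$. By \eqref{adjoint},
\[
\xi=\psi(w+b)+\nabla\psi+Y\in V(\Omega),
\]
and so $\CN(\xi)=0$. Lemma \ref{lem:key} with $\varphi=\psi$, the bounds \eqref{Y} and Hardy's inequality now give
\[
\tfrac12R^2\le C\norm{\nabla w}_{L^2(S)}\big(R+\norm{w/d}_2\big)+CR^{3/2}\le CR\norm{\nabla w}_{L^2(S)}+CR^{3/2}.
\]
For large $R$ this yields $\norm{\nabla w}_{L^2(S)}\ge R/C$, which completes the proof.\qed

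\end{document}
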